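# The weak type (1,1) constants for ℓ_p-balls are unbounded for every p > 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $2<p<\infty$ the weak type $(1,1)$ constant of the centered Hardy–Littlewood maximal operator over $\ell_p^n$-balls is at least $c_p\log n$. Among the $\ell_p$-balls, unboundedness was previously known only for the cube. For the cube we improve the lower bound $cn^{1/4}$ of Iakovlev and Strömberg to $c\sqrt n$.

## 1. Introduction

For a probability density $\Phi$ on $\mathbb R^N$, put $\Phi_t(x)=t^{-N}\Phi(x/t)$. Let $W(\Phi)$ be the least constant such that
$$\lambda\,\big|\{x:\sup_{t>0}\Phi_t*|f|(x)>\lambda\}\big|\le W(\Phi)\,\|f\|_1\qquad(f\in L^1,\ \lambda>0).$$
For a symmetric convex body $K$, write $W(K)=W(\mathbf 1_K/|K|)$. Let $B_p^n$ be the unit ball of $\ell_p^n$.

In 1983 Stein and Strömberg [12] asked whether $W(B_2^n)$ is bounded in $n$, and what happens when the Euclidean ball is replaced by other bodies. The best previous results are as follows.

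* **General bodies.** $W(K)=O(n\log n)$ for every symmetric convex body $K\subset\mathbb R^n$ [12].
* **Euclidean balls.** The bound $O(n)$ of [12] was improved to $O(\sqrt n\log n)$ by Spector and Stockdale [11]. A recent preprint of Wang, Yu, Zhang, Zhang and Zhao [13] gives $O(\log\log n)$.
* **Cubes.** Aldaz [1] proved that $W(B_\infty^n)\to\infty$. Aubrun [2] obtained the lower bound $c_\varepsilon(\log n)^{1-\varepsilon}$. Iakovlev and Strömberg [6] obtained $cn^{1/4}$, which is still the best bound recorded in [13, §2].

For $q>1$, the maximal operator over $B_p^n$ has dimension-free $L^q$ bounds. This is due to Müller [8] for $p<\infty$ and to Bourgain [3] for $p=\infty$. At the endpoint $q=1$, the survey of Bourgain, Mirek, Stein and Wróbel [4] notes that the cube is the only case with a definitive answer. To our knowledge, the boundedness of $W(B_p^n)$ has remained undecided for every finite $p$. We decide it for all $p>2$.

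For a nonzero finite-dimensional normed space $X$, let
$$B_p^n(X)=\Big\{x\in X^n:\sum_i\|x_i\|^p\le1\Big\}.$$

**Theorem 1.** *For every $2<p<\infty$ there is $c_p>0$ such that, for all $n$,*
$$W(B_p^n)\ge c_p\log n.$$
*More generally, let $1\le p<\infty$. Suppose that $p>2$, or that $X$ is not isometric to a subspace of $L_p$. Then $W(B_p^n(X))\ge c(p,X)\log n$ with $c(p,X)>0$.*

**Theorem 2.** *There is an absolute constant $c>0$ such that $W(B_\infty^n)\ge c\sqrt n$ for all $n$.*

Combined with the bound in [13], Theorem 1 shows that $W(B_p^n)$ grows strictly faster for every $p>2$ than for $p=2$. None of our proofs uses [13].

One may also take $p=2$ and let $X$ be a non-Euclidean plane close to the Euclidean one. This gives, for every $\varepsilon>0$, bodies within Banach–Mazur distance $1+\varepsilon$ of $B_2^{2n}$ whose constants are at least $c_\varepsilon\log n$.

We do not decide whether $W(B_p^n)$ is bounded for $1\le p\le2$, and we do not prove matching upper bounds.

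Theorem 1 is deduced from the following statement.

**Theorem 3.** *Let $\varphi$ be an even probability density on $\mathbb R^d$ with $\int e^{\eta|x|}\varphi(x)\,dx<\infty$ for some $\eta>0$. Suppose that $\widehat\varphi(\xi)=\int\cos\langle\xi,x\rangle\,\varphi(x)\,dx$ vanishes at some point of $\mathbb R^d$. Then $W(\varphi^{\otimes n})\ge c(\varphi)\log n$ with $c(\varphi)>0$.*

**Method.** We follow the strategy that Kabluchko, Prochno and Thäle [7] used for norms of random vectors in $B_p^n$. The Schechtman–Zinn representation [10] replaces the ball by independent $p$-generalized Gaussian coordinates, and one then applies the central limit theorem to sums of independent terms. Here the sums are the logarithms of the averages of a product measure.

The new step is to design that measure so that its averages at many radii have almost the same entropy but are far apart. All these radii then contribute to the same level set of the maximal function. For $p>2$ such a design is possible because the Fourier transform of $e^{-|x|^p}$ has a real zero.

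Lattice test measures for the cube come from [1, 2, 6]. The second moment argument in Lemma 6 is in the spirit of Pickands' double-sum method [9].

## 2. Reduction to independent random variables

**Lemma 4.** *Let $X=(\mathbb R^d,\|\cdot\|)$ and $1\le p<\infty$. Let $\varphi$ be the probability density proportional to $e^{-\|x\|^p}$. Then $W(B_p^n(X))\ge W(\varphi^{\otimes n})$.*

*Proof.* Put $K=B_p^n(X)$. We use the Schechtman–Zinn representation in the form
$$e^{-\sum_i\|x_i\|^p}=\int_0^\infty \mathbf 1_{rK}(x)\,pr^{p-1}e^{-r^p}\,dr.$$
It expresses $\varphi^{\otimes n}$ as a positive mixture of the densities $\mathbf 1_{rK}/|rK|$. Integrating in $x$ shows that the mixing measure has mass one. So the maximal function of $\varphi^{\otimes n}$ is pointwise at most that of $K$. ∎

Call a random locally finite positive measure $\nu$ on $\mathbb R^N$ *admissible* if its law is translation invariant and $\mathbb E\nu$ is Lebesgue measure. Products of independent admissible measures are admissible.

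**Lemma 5.** *If $\nu$ is admissible, $T\subset(0,\infty)$ is finite and $\lambda>0$, then*
$$\lambda\,\mathbb P\Big(\max_{t\in T}\Phi_t*\nu(0)>\lambda\Big)\le W(\Phi).$$

*Proof.* Let $\mu$ be a finite positive measure and let $f_\varepsilon$ be its mollifications. For each $t\in T$ we have $\Phi_t*f_\varepsilon\to\Phi_t*\mu$ in $L^1$, and hence almost everywhere along a common subsequence. Fatou's lemma gives
$$\lambda\,\big|\{\max_{t\in T}\Phi_t*\mu>\lambda\}\big|\le W(\Phi)\,\mu(\mathbb R^N).$$

Apply this to the restriction $\mu$ of $\nu$ to $[-L-r,L+r]^N$. For $x\in[-L,L]^N$,
$$\max_{t\in T}\Phi_t*\mu(x)\ge Z_r(x):=\max_{t\in T}\int_{x+[-r,r]^N}\Phi_t(x-y)\,d\nu(y).$$
The law of $Z_r(x)$ does not depend on $x$. Taking expectations gives
$$\lambda(2L)^N\,\mathbb P(Z_r(0)>\lambda)\le W(\Phi)(2L+2r)^N.$$
Let $L\to\infty$ and then $r\to\infty$. ∎

Taking $\nu$ to be Lebesgue measure gives $W(\Phi)\ge1$. It therefore suffices to prove the theorems for large $n$.

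**Lemma 6.** *For every $A\ge1$ there are $R_0,c>0$ with the following property. Let $(U_{i1},\dots,U_{iM})$, with $i$ in a finite index set, be independent random vectors such that $\frac12\le U_{ij}\le2$ and $\mathbb EU_{ij}=1$. Put*
$$L_j=\prod_iU_{ij},\qquad \rho(j,k)^2=\sum_i\mathbb E(U_{ij}-U_{ik})^2.$$
*Suppose there are $R\ge R_0$ and $D\in\mathbb R$ such that, for every $j$,*

* *(a) $R^2/A\le\sum_i\operatorname{Var}U_{ij}\le AR^2$;*
* *(b) $\big|\sum_i\mathbb E[U_{ij}\log U_{ij}]-D\big|\le AR$;*
* *(c) $\sum_k e^{-\rho(j,k)^2/16}\le A$.*

*Then $\lambda\,\mathbb P(\max_jL_j>\lambda)\ge cM/R$ for some $\lambda>0$.*

*Proof.* Let $H_{jk}=\mathbb E\sqrt{L_jL_k}$. For $u,v\in[\frac12,2]$ we have $(\sqrt u-\sqrt v)^2\ge(u-v)^2/8$. Hence
$$H_{jk}=\prod_i\Big(1-\tfrac12\mathbb E\big(\sqrt{U_{ij}}-\sqrt{U_{ik}}\big)^2\Big)\le e^{-\rho(j,k)^2/16}.\tag{1}$$

Let $\mathbb Q_{jk}$ be the probability measure with density $\sqrt{L_jL_k}/H_{jk}$ with respect to $\mathbb P$. The vectors remain independent under $\mathbb Q_{jk}$. The law of the $i$-th vector is multiplied by the density
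$$\sqrt{U_{ij}U_{ik}}\big/\,\mathbb E\sqrt{U_{ij}U_{ik}}\in[\tfrac12,4].$$
Since $\operatorname{Var}Y=\min_a\mathbb E(Y-a)^2$, the variance of any function of that vector changes by a factor in $[\frac12,4]$. Also, the derivative of $\log$ on $[\frac12,2]$ lies in $[\frac12,2]$. By (a), the variance $\sigma_{jk}^2$ of $\log L_j$ under $\mathbb Q_{jk}$ therefore satisfies
$$R^2/(8A)\le\sigma_{jk}^2\le16AR^2.$$

After centering, the summands $\log U_{ij}$ are bounded by $\log4<2$. The Berry–Esseen inequality bounds the Kolmogorov distance to the normal law by the sum of the centered third absolute moments divided by $\sigma_{jk}^3$. Here this is at most $2/\sigma_{jk}$. So, for every interval $I$, the probability $\mathbb Q_{jk}(\log L_j\in I)$ differs by at most $4/\sigma_{jk}$ from the probability of $I$ under the normal law with the same mean and variance.

Set
$$\kappa=(2\pi)^{-1/2}e^{-4A(A+1)^2},\qquad b=R_0=3/\kappa,\qquad E_j=\{|\log L_j-D|<b\}.$$
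The normal density is at most $1/(2\sigma_{jk})$, so
$$\mathbb Q_{jk}(E_j)\le(b+4)/\sigma_{jk}\le C_A/R.\tag{2}$$

Under $\mathbb Q_{jj}$, the mean of $\log L_j$ is $\sum_i\mathbb E[U_{ij}\log U_{ij}]$. By (b), every point of $(D-b,D+b)$ lies within $(A+1)R$ of this mean. The normal density on that interval is thus at least $\kappa/\sigma_{jj}$, and
$$\mathbb Q_{jj}(E_j)\ge(2b\kappa-4)/\sigma_{jj}\ge 1/(2\sqrt A\,R).\tag{3}$$

Returning to $\mathbb P$, we have
$$\mathbb P(E_j)\ge e^{-D-b}\,\mathbb Q_{jj}(E_j),\qquad \mathbb P(E_j\cap E_k)\le e^{-D+b}H_{jk}\,\mathbb Q_{jk}(E_j).$$
By the Cauchy–Schwarz inequality, (1)–(3) and (c),
$$\mathbb P\Big(\bigcup_jE_j\Big)\ge\frac{\big(\sum_j\mathbb P(E_j)\big)^2}{\sum_{j,k}\mathbb P(E_j\cap E_k)}\ge c_A\,e^{-D}\frac MR.$$
Take $\lambda=e^{D-b}$. ∎

## 3. The cube: proof of Theorem 2

We use a rectangular lattice whose spacings are chosen so that the entropy in (b) is constant, up to $O(1)$, on a fixed interval of radii. All constants in this section are absolute.

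Let $\theta$ be uniform on $[0,1]$, and put
$$N(u)=\#\big((\theta+\mathbb Z)\cap[-u/2,u/2]\big),\qquad U(u)=N(u)/u.$$
The count $N(u)$ is nondecreasing in $u$. It equals $\lfloor u\rfloor+1$ with probability $u-\lfloor u\rfloor$, and $\lfloor u\rfloor$ otherwise. For $1\le u\le3$ we have $\mathbb EU(u)=1$ and $\frac12\le U(u)\le2$ almost surely. With $\gamma=\log(27/16)$, direct computation gives
$$\mathbb E[U(u)\log U(u)]=(\log4)\Big(1-\frac1u\Big)+\gamma\Big(1-\frac2u\Big)_+-\log u.\tag{4}$$

Put $\delta=1/20$, and define $a$ by
$$\frac{e^\delta-1}{2\gamma}+\frac{1-\delta/\gamma}{a}=\frac1{\log4}.\tag{5}$$
Numerically, $\gamma=0.523\ldots$ and $a=1.345\ldots$. Let $m=\lfloor\delta n/\gamma\rfloor$, so that $m<n/2$, and set
$$a_i=2e^{-\gamma i/n}\quad(1\le i\le m),\qquad a_i=a\quad(m<i\le n).$$
For $0\le s\le\delta$, all the numbers $a_ie^s$ lie in $[1,3]$. Those with $i>m$ lie in $[1.3,1.5]$.

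Let $\theta_1,\dots,\theta_n$ be independent copies of $\theta$, and let $U_i$ be the corresponding copies of $U$. Let $\nu_i$ put mass $1/a_i$ at each point of $(\theta_i+\mathbb Z)/a_i$. The product $\nu=\bigotimes_i\nu_i$ is admissible. Its average over the centered cube of side $e^s$ is $\prod_iU_i(a_ie^s)$. We apply Lemma 6 with
$$U_{ij}=U_i(a_ie^{\delta j/n})\quad(1\le j\le n),\qquad M=n,\qquad R=\sqrt n.$$

**Condition (a).** Each variance is at most $1/4$. For $i>m$ it equals $(u-1)(2-u)/u^2$ for some $u\in[1.3,1.5]$, so it is bounded below by a positive constant.

**Condition (b).** Comparing sums with integrals and using (5), we get, uniformly for $s\in[0,\delta]$,
$$\sum_i\frac1{a_i}=\frac n{\log4}+O(1)$$
and
$$\gamma\sum_i\Big(1-\frac2{a_ie^s}\Big)_+=n\int_0^s(1-e^{y-s})\,dy+O(1)=n(s-1+e^{-s})+O(1).$$
By (4), the total entropy at side length $e^s$ is
$$n\log4-ne^{-s}+n(s-1+e^{-s})-ns-\sum_i\log a_i+O(1).$$
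The terms involving $s$ cancel. Thus (b) holds with $D=n(\log4-1)-\sum_i\log a_i$.

**Condition (c).** Let $1.3\le u<v\le1.5$. With probability $v-u$ we have $N(u)=1$ and $N(v)=2$. On this event,
$$U(v)-U(u)\ge 2/1.5-1/1.3>1/2.$$
So $\mathbb E(U(v)-U(u))^2\ge(v-u)/4$. Summing over $i>m$ gives $\rho(j,k)^2\ge\delta|j-k|/8$, which implies (c).

Lemmas 5 and 6 now give $W(B_\infty^n)\ge cM/R=c\sqrt n$. ∎

## 4. A Fourier zero produces a narrow peak

In Sections 4 and 5, $\varphi$ is as in Theorem 3, and constants may depend on $\varphi$ only.

Fix $\zeta$ with $\widehat\varphi(\zeta)=0$. The function $s\mapsto\widehat\varphi(e^s\zeta)$ is real analytic, because $\varphi$ has an exponential moment. It tends to $1$ as $s\to-\infty$. So its zero at $s=0$ has a finite order $q\ge1$.

For a sufficiently small fixed $\tau>0$, the function $G(x)=\widehat\varphi(e^{\tau x}\zeta)$ therefore satisfies
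$$|G(x)|=|x|^qe^{\alpha(x)},\qquad|\alpha'(x)|\le\tfrac1{10},\quad|\alpha''(x)|\le\tfrac1{10}\qquad(|x|\le2),\tag{6}$$
with $\alpha$ smooth. Also $|G|\le1$.

**Lemma 7.** *For every integer $J\ge1$ there are points $x_1,\dots,x_\ell\in[-1,1]$, with $\ell\le47J$ and repetitions allowed, such that $F(x)=\prod_{k=1}^\ell G(x-x_k)$ satisfies*

1. $|F(0)|\ge e^{-CJ}$;
2. $|F(x)|\ge c|F(0)|$ *for* $|x|\le1/(2J)$;
3. $|F(x)|\le C|F(0)|/(J|x|)$ *for* $0<|x|\le1/2$.

*Proof.* Take each of the points $k/J$, $0<|k|\le J$, once. Add $20J$ copies of $-1$ and $N$ copies of $1$, where
$$N=\Big\lfloor\frac{\Lambda}{q-\alpha'(-1)}\Big\rfloor,\qquad\Lambda=20J\big(q+\alpha'(1)\big)+\sum_{0<|k|\le J}\alpha'(-k/J).$$
By (6), $|\Lambda-20qJ|\le2.2J$. Hence $0\le N\le25J$ and $\ell\le47J$.

Since $J!/J^J\ge e^{-J}$ and $\alpha$ is bounded,
$$|F(0)|=(J!/J^J)^{2q}\exp\Big(\sum_{k=1}^\ell\alpha(-x_k)\Big)\ge e^{-CJ}.$$
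This proves assertion 1.

For $|x|\le1/2$, Euler's product for the sine gives
$$\frac{|F(x)|}{|F(0)|}=\Big|\frac{\sin\pi Jx}{\pi Jx}\Big|^qe^{\psi(x)},\tag{7}$$
where
$$\begin{aligned}\psi(x)={}&-q\sum_{k>J}\log\Big(1-\frac{J^2x^2}{k^2}\Big)+20Jq\log(1+x)+Nq\log(1-x)\\&+\sum_{k=1}^\ell\big(\alpha(x-x_k)-\alpha(-x_k)\big).\end{aligned}$$
We have $\psi(0)=0$ and $\psi'(0)=\Lambda-N(q-\alpha'(-1))$. The choice of $N$ gives $|\psi'(0)|\le q+1$.

For $k>J$, put $y=J^2x^2/k^2\le1/4$. The second derivative of $-\log(1-J^2x^2/k^2)$ is
$$\frac{2J^2}{k^2}\cdot\frac{1+y}{(1-y)^2}\in\Big[0,\frac{40J^2}{9k^2}\Big].$$
Moreover, $\sum_{k>J}k^{-2}\le1/J$, and the second derivatives of $\log(1\pm x)$ lie in $[-4,-\frac49]$. Therefore, on $[-\frac12,\frac12]$,
$$-CJ\le\psi''\le\frac{40}9qJ+\frac J5-(20J+N)\Big(\frac{4q}9-\frac1{10}\Big)<0.$$
It follows that $\psi\le q+1$ on $[-\frac12,\frac12]$, and that $\psi\ge-C$ for $|x|\le1/(2J)$. Assertions 2 and 3 now follow from (7). ∎

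## 5. Proof of Theorem 3

Let $J$ be a large multiple of $4$, and take $F$ from Lemma 7. For integers $|r|\le J^2/2$, put
$$\beta_r=F(r/J^2),\qquad S=\sum_{|r|\le J^2/2}\beta_r^2.$$
Then $|\beta_r|\le1$. Assertions 1 and 2 of Lemma 7 give $S\ge cJF(0)^2\ge e^{-CJ}$. Assertion 3 gives, for integers $w\ge1$,
$$\sum_{w<|r|\le J^2/2}\beta_r^2\le\frac{CJ^2F(0)^2}{w}\le\frac{C_1J}{w}\,S.\tag{8}$$
Choose
$$K=\lceil2J^4/S\rceil,\qquad\varepsilon=\Big(\frac{2J^2}{KS}\Big)^{1/2}\le\frac1J.$$

**The measure.** For each pair of integers $(i,v)$ with $|i|\le J^2/4$ and $1\le v\le K$, reserve a separate block of $\ell$ of the $n$ factors of $(\mathbb R^d)^n$. This requires
$$\ell K(J^2/2+1)\le e^{C_2J}$$
factors, and we assume $n\ge e^{C_2J}$.

On block $(i,v)$, take the measure with density
$$1+\varepsilon\cos\big(\theta_{i,v}+\langle\xi_i,z\rangle\big),\qquad \xi_i=\big(e^{-\tau(i/J^2+x_k)}\zeta\big)_{k=1}^\ell,\qquad z\in(\mathbb R^d)^\ell.$$
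The phases $\theta_{i,v}$ are independent and uniform on $[0,2\pi]$. On the unused factors, take Lebesgue measure. Let $\nu$ be the product of all these measures. A translation only shifts the phases, so $\nu$ is admissible.

**The radii.** Take $t_j=e^{\tau j/J^2}$ for integers $|j|\le J^2/8$. By the definitions of $G$ and $F$,
$$\widehat{\varphi^{\otimes\ell}}(t_j\xi_i)=\prod_{k=1}^\ell G\Big(\frac{j-i}{J^2}-x_k\Big)=\beta_{j-i}.$$
Since $\varphi$ is even,
$$(\varphi^{\otimes n})_{t_j}*\nu(0)=\prod_{i,v}U_{(i,v),j},\qquad U_{(i,v),j}=1+\varepsilon\beta_{j-i}\cos\theta_{i,v}.$$
These factors have mean one and lie in $[\frac12,2]$. We verify the hypotheses of Lemma 6 with $R=J$, $M=J^2/4+1$, and $A$ independent of $J$.

**Condition (a).** The total variance at radius $t_j$ is
$$V_j=\frac{J^2}S\sum_{|i|\le J^2/4}\beta_{j-i}^2.$$
The indices $j-i$ lie in $[-3J^2/8,3J^2/8]$ and include all integers $|r|\le J^2/8$. By (8), $V_j=J^2+O(J)$.

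**Condition (b).** For $|y|\le1/J$,
$$(1+y)\log(1+y)=y+\tfrac12y^2\big(1+O(1/J)\big).$$
So the total entropy is $\frac12V_j(1+O(1/J))=J^2/2+O(J)$. Take $D=J^2/2$.

**Condition (c).** Let $h=k-j$ with $1\le h\le J^2/4$. Then
$$\rho(j,k)^2\ge\frac{J^2}{S}\,\Delta^2,\qquad\text{where}\quad\Delta^2=\sum_{|r|\le J^2/8}(\beta_r-\beta_{r+h})^2.$$

Put $w=\lceil10C_1J\rceil$ and $m=\lfloor2w/h\rfloor+1$. For large $J$ we have $3w\le J^2/8$. Consider the vectors
$$b_l=(\beta_{r+lh})_{|r|\le w},\qquad 0\le l\le m.$$
They are well defined because $w+mh\le3w+h\le J^2/2$.

By (8), $\|b_0\|_2^2\ge0.9S$. Since $mh>2w$, every index occurring in $b_m$ exceeds $w$, so $\|b_m\|_2^2\le0.1S$. For $l<m$ and $|r|\le w$ we have $|r+lh|\le3w$, so $\|b_l-b_{l+1}\|_2\le\Delta$. The triangle inequality gives
$$m\Delta\ge\|b_0\|_2-\|b_m\|_2\ge\tfrac12\sqrt S.$$
Hence
$$\rho(j,k)\ge\frac J{2m}\ge c\min(J,|j-k|).$$
Consequently,
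$$\sum_ke^{-\rho(j,k)^2/16}\le\sum_{h\in\mathbb Z}e^{-c'h^2}+Me^{-c'J^2}\le C.$$

Lemmas 5 and 6 now give $W(\varphi^{\otimes n})\ge cM/R\ge cJ/4$ whenever $J$ is large and $n\ge e^{C_2J}$. Taking $J$ to be the largest multiple of $4$ not exceeding $(\log n)/C_2$ proves the theorem. ∎

## 6. Proof of Theorem 1

Let $\varphi$ be the probability density proportional to $e^{-\|x\|^p}$ on $X=(\mathbb R^d,\|\cdot\|)$. It is even, and it has an exponential moment because $p\ge1$. By Lemma 4 and Theorem 3, it suffices to show that $\widehat\varphi$ has a real zero.

Suppose it has none. Since $\widehat\varphi$ is real and continuous, with $\widehat\varphi(0)=1$, it is positive everywhere. A bounded, continuous, integrable function with nonnegative Fourier transform has an integrable Fourier transform. Fourier inversion therefore gives a random vector $Z$ with
$$e^{-\|x\|^p}=\mathbb Ee^{i\langle x,Z\rangle}\qquad(x\in\mathbb R^d).\tag{9}$$

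If $p>2$, this is impossible by a classical argument. For $\|x\|=1$, Fatou's lemma gives
$$\mathbb E\langle x,Z\rangle^2\le\lim_{t\to0}\frac{2(1-e^{-|t|^p})}{t^2}=0.$$
So $\langle x,Z\rangle=0$ almost surely, contradicting (9). Taking $X=\mathbb R$, this proves the assertion about $B_p^n$.

If $1\le p\le2$, we use the theorem of Bretagnolle, Dacunha-Castelle and Krivine [5]: in this range, $e^{-\|x\|^p}$ is positive definite if and only if $X$ embeds isometrically in $L_p$. Thus (9) contradicts the hypothesis on $X$. ∎
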